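\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=0.8in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\bit}{\{0,1\}}
\newcommand{\patrascu}{P\u{a}tra\c{s}cu}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{lemma}{Lemma}

\title{Near-Quadratic 3SUM-Indexing Lower Bounds\\ from the Hardness of Local Decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Goldstein, Kopelowitz, Lewenstein and Porat conjectured that $3$SUM-Indexing with constant query time requires essentially quadratic space. The known lower bounds for $T$ probes, including the adaptive bound of Chung and Larsen, do not exceed $n^{1+O(1/T)}$. We show that the conjecture holds up to a factor $n^{o(1)}$ unless there is a breakthrough in coding theory. Any data structure with $O(1)$ probes and space $n^{2-\delta}$, which may be adaptive, randomized and non-linear, yields a locally decodable code with $O(1)$ queries and polynomial length. For deterministic bit probe data structures, the code is binary and tolerates constant noise, so it would refute the classical conjecture that such codes need superpolynomial length. In general, the code has word-sized symbols and tolerates noise $k^{-\eps}$ on $k$-bit messages, for any fixed $\eps>0$. The same holds for Set Disjointness, reachability and distance oracles in sparse graphs, and range mode. For non-adaptive data structures our reduction loses only a factor $O(T^2)$. As a consequence, even a length lower bound of $k^{1.01}$ for all binary constant-query codes would break the cell sampling barrier.
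\end{abstract}

\section{Introduction}
The $3$SUM problem asks whether some two out of $n$ given elements of an abelian group add up to a third. Its presumed quadratic complexity was used to explain the running times of geometric algorithms by Gajentaan and Overmars~\cite{GO95}, and of many other algorithms after the work of \patrascu~\cite{Pat10}. Alman and Vassilevska Williams~\cite{AV26} have recently given a truly subquadratic algorithm. This makes it natural to ask what evidence supports the related conjectures on which conditional lower bounds for static data structures rest.

\paragraph{$3$SUM-Indexing.}
The data structure version of the problem is due to Demaine and Vadhan~\cite{DV01} and to Goldstein, Kopelowitz, Lewenstein and Porat~\cite{GKLP17}.

\begin{definition}[$3$SUM-Indexing]
The input consists of two $n$-element subsets $A_1,A_2$ of a finite abelian group $G$. A query is an element $z\in G$, and asks whether $z=a_1+a_2$ for some $a_1\in A_1$ and $a_2\in A_2$.
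\end{definition}

We work in the cell probe model. The input is stored in $S$ cells of $w$ bits, a query probes at most $T$ cells, and computation is free. A data structure is \emph{non-adaptive} if the probed addresses depend on the query alone. A \emph{randomized} data structure shares random coins between preprocessing and queries, and errs with probability at most $1/3$ on every input and query.

A dictionary of all pair sums has $T=O(1)$ and $S=O(n^2)$. The most basic conjecture about the problem says that this is optimal.

\begin{conjecture}[\cite{GKLP17}]\label{cnj:main}
If a data structure solves $3$SUM-Indexing with $T=O(1)$, then $S=\tilde\Omega(n^2)$.
\end{conjecture}

With more probes, truly subquadratic space is possible. Golovnev et al.~\cite{GGHPV20} and Kopelowitz and Porat~\cite{KP19} achieve $S=\tilde O(n^{2-\delta})$ with $T=\tilde O(n^{3\delta})$. Dinur and Golovnev~\cite{DG26} improve this for large $T$, and Chan et al.~\cite{CIMY26} obtain truly subquadratic preprocessing time. All of these need polynomially many probes to save a polynomial factor in space. In the other direction, Chung and Larsen extended a non-adaptive lower bound from~\cite{GGHPV20} to all data structures.

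\begin{theorem}[\cite{CL23}]\label{thm:previous}
In cyclic groups and XOR groups of size $O(n^2)$, every data structure for $3$SUM-Indexing with $w=\Omega(\lg n)$ has $T=\Omega(\lg n/\lg(Sw/n))$.
\end{theorem}

In terms of space, this says $Sw\ge n^{1+\Omega(1/T)}$. The exponent tends to $1$ as $T$ grows, whereas Conjecture~\ref{cnj:main} predicts that it stays at $2$. All known lower bounds for explicit problems with polynomially many queries decay in this way~\cite{Sie04,Lar12,KPI25,GLY25}. This is known as the cell sampling barrier.

\paragraph{Set Disjointness.}
A second source of conditional lower bounds is the following problem.

\begin{definition}[$r$-Set Disjointness]
The input consists of $r$ families of $m$ sets $X_{\ell,i}\subseteq[U]$, where $\ell\in\{1,\dots,r\}$ and $i\in[m]=\{0,\dots,m-1\}$. A query is a tuple $q\in[m]^r$. An element of $X_{1,q_1}\cap\dots\cap X_{r,q_r}$ is a \emph{witness} of $q$, and the answer is $1$ if $q$ has a witness and $0$ otherwise.
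\end{definition}

For $r=2$, constant query time is again conjectured to require nearly quadratic space~\cite{CP10,PR14,GKLP17}. \patrascu~\cite{Pat11} raised the same question for reachability in sparse directed graphs.

\paragraph{Locally Decodable Codes.}
We connect these conjectures to an older open problem, which goes back to Katz and Trevisan~\cite{KT00}.

\begin{definition}[Locally Decodable Code]
A map $C:\bit^k\to\Sigma^L$ is a \emph{$(Q,\nu)$-LDC} if it has a randomized, possibly adaptive, decoder with the following property. Given an index $b\in[k]$ and access to any word that differs from some $C(x)$ in at most $\nu L$ positions, the decoder reads at most $Q$ symbols and outputs $x_b$ with probability at least $2/3$.
\end{definition}

For constant $Q\ge3$ and constant $\nu$, the best known binary codes are matching vector codes~\cite{Yek08,Efr12}, whose length $\exp(k^{o(1)})$ is far from polynomial. The best lower bound is $\tilde\Omega(k^{Q/(Q-2)})$~\cite{KW04,AGKM23,BHKL25,JM25}. The following is the central conjecture of the area.

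\begin{hypothesis}\label{hyp:bit}
For all constants $Q$ and $\nu>0$, binary $(Q,\nu)$-LDCs have length $k^{\omega(1)}$.
\end{hypothesis}

For data structures with words of logarithmic size, we use a stronger form.

\begin{hypothesis}\label{hyp:word}
There is an $\eps>0$ such that for every constant $Q$, all $(Q,k^{-\eps})$-LDCs with symbols of $O(\lg k)$ bits have length $k^{\omega(1)}$.
\end{hypothesis}

Non-adaptive codes with such symbols, constant noise and polynomial length correspond to private information retrieval with constantly many servers and logarithmic communication~\cite{KT00,GKST06}, which is also a long-standing open problem. Hypothesis~\ref{hyp:word} is less standard in that it also covers adaptive decoders and sub-constant noise. We know of no construction that comes close to violating it.

\subsection{Our Contributions}
Our main theorem turns any fast data structure for Set Disjointness that saves a polynomial factor over the table of all answers into a short code. It uses no hypothesis.

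\begin{theorem}\label{thm:main}
Fix an integer $r\ge2$ and constants $\alpha,\delta,\eps\in(0,1]$, and let $m$ be sufficiently large. Suppose that $r$-Set Disjointness with $m$ sets per family and universe size $\lfloor m^\alpha\rfloor$ has a randomized adaptive data structure with $S\le m^{r-\delta}$ cells of $w$ bits and $T\le\lg m$ probes. Then for some $k=m^{\Omega(1)}$, there is an $(O(T^2),k^{-\eps})$-LDC that encodes $k$ bits into at most $m^{r+1}$ symbols of $w+O(\lg m)$ bits.
\end{theorem}

Through standard reductions, this gives the optimal space exponent for all the problems above.

\begin{theorem}\label{thm:consequences}
Assume Hypothesis~\ref{hyp:word}. Then randomized adaptive data structures with $T=O(1)$ and $w=O(\lg n)$ require:
\begin{enumerate}
\item $S\ge n^{2-o(1)}$ for $3$SUM-Indexing in any cyclic group or XOR group $(\bit^d,\oplus)$ of size at least $n^2$;
\item $S\ge n^{r-o(1)}$ for $r$-Set Disjointness on at most $n$ sets of total size at most $n$, for every fixed $r\ge2$;
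\item $S\ge n^{2-o(1)}$ for reachability in acyclic graphs with $n$ edges, for distance oracles of stretch less than $2$ in undirected graphs with $n$ edges, and for range mode in arrays of length $n$.
\end{enumerate}
\end{theorem}

These lower bounds are conditional, and we do not prove Conjecture~\ref{cnj:main} outright. We also lose a factor $n^{o(1)}$ where the conjecture allows a polylogarithmic one, and we do not cover the polylogarithmic universes of~\cite{PR14}. What we gain is that these conjectures no longer have to be assumed separately. Each follows, in its $n^{2-o(1)}$ form, from one information-theoretic statement about codes.

The proof of Theorem~\ref{thm:main} hides a message in a random input, so that each message bit controls the answers to about a $1/k$ fraction of the queries. A small data structure must use its typical cell for far more than $k$ queries. One may therefore hope that the queries controlled by one bit are spread over the entire memory, so that corrupting a few cells affects few of them. Adaptivity breaks this argument. The query algorithm may first identify a witness and then check it in a cell reserved for that witness, and such cells are cheap to corrupt. Our main idea is that in this case the \emph{address} of the cell already reveals the message bit. We stop the query algorithm just before its first revealing probe, and show that an extra table can recognize such addresses while still being accessed evenly.

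\paragraph{Non-Adaptive Data Structures.}
Without adaptivity, a much simpler reduction loses almost nothing.

\begin{theorem}\label{thm:nonadaptive}
Let $n$ be a power of two, $n\le S\le n^2$ and $T\le n/8$. A deterministic non-adaptive data structure for $3$SUM-Indexing in $(\bit^{2\lg n+1},\oplus)$ yields a $(T,1/(192T^2))$-LDC with a non-adaptive decoder that encodes $\Omega(n^2/S)$ bits into $O(T^2S)$ symbols of $w$ bits.
\end{theorem}

This is informative well beyond constant $T$. For example, space $\tilde O(n)$ with polylogarithmic $T$ and $w$ would give binary codes of length $\tilde O(k)$ with polylogarithmically many queries and inverse polylogarithmic noise. The best codes of this length that we know of make $\exp(\tilde O(\sqrt{\lg k}))$ queries~\cite{KMRS17}.

\paragraph{Bit Probe Data Structures.}
For $w=1$, the classical hypothesis suffices, even against adaptive data structures. Partial progress on it also transfers.

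\begin{theorem}\label{thm:bitprobe}
Consider deterministic adaptive data structures with $w=1$ and $T=O(1)$.
\begin{enumerate}
\item All lower bounds of Theorem~\ref{thm:consequences} hold under Hypothesis~\ref{hyp:bit}.
\item Suppose that for some $c>1$, binary $(Q,\nu)$-LDCs have length $\Omega(k^c)$ for all constants $Q$ and $\nu>0$. Then $3$SUM-Indexing in the group of Theorem~\ref{thm:nonadaptive} requires $S=\Omega(n^{2c/(c+1)})$.
\end{enumerate}
\end{theorem}

The exponent $2c/(c+1)$ exceeds $1$ and does not depend on $T$. Thus any exponent $c>1$ for codes that is independent of the number of queries breaks the cell sampling barrier.

\paragraph{Related Work.}
The closest precedents that we know of concern other objects. Dvir~\cite{Dvi11} derives matrix rigidity from conjectured lower bounds for linear locally correctable codes. Bri\"et, Dvir and Gopi~\cite{BDG17} obtain LDCs from distributions whose small samples fail to be pseudorandom. Static lower bounds are known to imply rigidity and circuit lower bounds~\cite{DGW19,Vio19}, which is the opposite direction to ours. The data structure lower bounds of~\cite{KPI25,GLY25} share techniques with lower bounds for LDCs, but remain subject to the barrier. Among our tools, the view of an LDC as a code whose decoder spreads its queries evenly is from~\cite{KT00}. Balancing the accesses to a table by replicating cells was studied by Aspnes, Eisenstat and Yin~\cite{AEY12}.

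\section{Reduction from Local Decoding to Set Disjointness}\label{sec:main}
In this section we prove Theorem~\ref{thm:main}. We first encode the message in a table that depends on a random seed, and give a weak test for each message bit. We then concatenate the tables of several seeds. Hidden constants depend on $r,\alpha,\delta$ and $\eps$. We often use the following Chernoff bound: if $Y$ is a sum of independent random variables with values in $[0,\tau]$ and $\mathbb E[Y]\le\tau$, then
\begin{equation}\label{eq:chernoff}
\Pr[Y>\lambda\tau]\le2^{-\lambda}\qquad\text{for all }\lambda\ge6.
\end{equation}

Some cells of a data structure may be probed far more often than others, and the decoder will not know which. The next lemma deals with this. It is the source of the factor $k^{-\eps}$ in the noise.

\begin{lemma}\label{lem:layout}
Fix an integer $J\ge1$, and let $W$ be a sufficiently large integer. There are a random string $H$, a length $P\le W\lg^7W$, and a randomized lookup procedure that reads at most $2(J+1)$ symbols, with the following property. Take any set of keys in $[W]$, where each key $y$ has a $w$-bit value and a weight $\mu(y)\ge1$, and the weights sum to at most $W$. With probability at least $1-1/W$ over $H$, there is a table of $P$ symbols of $w+O(\lg W)$ bits such that:
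\begin{enumerate}
\item given only $H$ and a key $y$, the lookup always returns the value of $y$;
\item every position $z$ satisfies $\sum_y\mu(y)\Pr[\text{the lookup of $y$ reads $z$}]\le2W^{1/J}\lg^2W$.
\end{enumerate}
\end{lemma}
We prove it last in this section.

\paragraph{Parameters.}
Let $\gamma$ be the largest power of two that is at most $1/(32r)$. By taking the majority of $O(1)$ independent copies, we may assume that the data structure errs with probability at most $\gamma$. This multiplies $S$ and $T$ by a constant, so now $S\le m^{r-\delta/2}$ and $T=O(\lg m)$. We may also assume that every query makes exactly $T$ probes.

Let $k$ be the largest power of two that is at most $\min\{m^{\alpha/(4r)},m^{\delta/(2r+6)},m^{1/6}\}$, and set
\[
N=m^r,\qquad p=k^{-4},\qquad U=\gamma k^{4r},\qquad t=\lg^2m .
\]
Then $U\le m^\alpha$, so the data structure works for the universe $[U]$. We also have
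\[
Up^r=\gamma\qquad\text{and}\qquad S\le N/k^{r+3}.
\]
Partition $[U]$ into $k^2$ \emph{classes} of equal size.

\paragraph{Constructing the Input.}
A \emph{variable} is a triple $(\ell,i,e)$, and it is \emph{present} if $e\in X_{\ell,i}$. A \emph{seed} consists of the following random choices:
\begin{enumerate}
\item a uniform family $\ell\in\{1,\dots,r\}$ and an independent uniform stopping time $s\in\{1,\dots,T+1\}$;
\item the coins of the data structure, and the string $H$ of Lemma~\ref{lem:layout} for $W=4TN$, where the constant $J$ is large enough that $W^{1/J}\le k^{\eps/2}$;
\item all sets outside family $\ell$, where each variable is present independently with probability $p$;
\item an independent label for each variable of family $\ell$. Each of the $2k$ labels $(b,\beta)\in[k]\times\bit$ has probability $p/k$, and with the remaining probability the variable is unlabeled.
\end{enumerate}
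Given a message $x\in\bit^k$, we make a variable of family $\ell$ present exactly if its label is $(b,x_b)$ for some $b$. For any fixed $x$, $\ell$ and $s$, all variables of all families are then present independently with probability $p$. In particular, the input is independent of $(\ell,s)$.

\paragraph{Constructing the Table.}
Build the data structure on this input, and let $c_j(q)$ be the address of the $j$'th probe of query $q$. For a step $j\in\{1,\dots,T\}$, an address $c$ and a class $f$, define
\begin{align*}
d_j(c)&=|\{q: c_j(q)=c\}|,\\
d_j(c,f)&=|\{q: c_j(q)=c,\text{ and $q$ has exactly one witness, which lies in $f$}\}|.
\end{align*}
Call the triple $(j,c,f)$ \emph{flagged} if $d_j(c)>0$ and $d_j(c,f)\ge d_j(c)/k$. For each $j$ and $c$, at most $k$ of the $k^2$ classes are flagged. A flag thus says that the address $c$ points to the class of the witness.

We create two kinds of keys:
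\begin{enumerate}
\item the key $(j,c)$, whose value is the content of cell $c$ and whose weight is $\mu(j,c)=k+d_j(c)$;
\item the key $(j,c,f)$, whose value is $1$ if the triple is flagged and $0$ otherwise, and whose weight is $\mu(j,c,f)=k+d_j(c)/k^2+d_j(c,f)$.
\end{enumerate}
The total weight is at most $T(Sk(k^2+1)+3N)\le W$. The set of keys does not depend on the input, so we can fix a numbering of it by elements of $[W]$. The \emph{table} of the seed and the message is the one given by Lemma~\ref{lem:layout}. If $H$ fails for these weights, the table consists of $P$ arbitrary symbols.

\paragraph{Testing a Bit.}
Let $b\in[k]$. Call $e$ a \emph{candidate} of a query $q$ if $e\in X_{\ell',q_{\ell'}}$ for every $\ell'\ne\ell$. A \emph{pair} $(q,e)$ consists of a query and one of its candidates, and it \emph{belongs} to the variable $(\ell,q_\ell,e)$. A variable is \emph{marked} if its label is $(b,1)$, and then so are the pairs that belong to it. Let $\Lambda$ be the set of marked pairs. It is determined by $b$ and the seed. For a marked pair $(q,e)$, the element $e$ is a witness of $q$ if and only if $x_b=1$.

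The \emph{test on a pair} $(q,e)$ runs as follows:
\begin{enumerate}
\item Simulate the first $s-1$ probes of $q$, answering probe $j$ by a lookup of the key $(j,c_j(q))$.
\item If $s\le T$, the next address $c_s(q)$ is now known. Look up the key $(s,c_s(q),f)$, where $f$ is the class of $e$, and output its value.
\item If $s=T+1$, output the answer of the query algorithm.
\end{enumerate}
The \emph{test for $b$} runs this on a uniformly random pair in $\Lambda$. It outputs $0$ if $\Lambda$ is empty or a lookup fails. It reads at most $2(J+1)T$ symbols.

The next lemma is the core of the proof. When we speak of the keys that a pair looks up, or of its output, we mean the run in which all lookups return the true values.

\begin{lemma}\label{lem:safe}
Let $a=1/(2r(T+1))$, and fix $x\in\bit^k$ and $b\in[k]$. For each seed one can declare some of the pairs in $\Lambda$ \emph{safe}, such that:
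\begin{enumerate}
\item the test on a safe pair outputs $x_b$;
\item each key $y$ is looked up by at most $t\mu(y)/k$ safe pairs;
\item if there is a safe pair, then $H$ does not fail and $|\Lambda|\ge0.9\gamma N/k$;
\item over a random seed, the expected fraction of $\Lambda$ that is safe is at least $a$ if $x_b=1$, and at least $1-a/4$ if $x_b=0$. The fraction counts as $0$ if $\Lambda$ is empty.
\end{enumerate}
\end{lemma}

\paragraph{Analysis.}
We first derive Theorem~\ref{thm:main} from the two lemmas. Fix a seed, $x$ and $b$, and corrupt a fraction $\phi$ of the table. Call a run of the test for $b$ \emph{disturbed} if it picks a safe pair and reads a corrupted position. Up to its first such read, the run agrees with the run on the intact table that uses the same randomness. A union bound over the corrupted positions, with both lemmas, shows that a run is disturbed with probability at most
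\begin{equation}\label{eq:disturbed}
\phi P\cdot\frac{t/k}{0.9\gamma N/k}\cdot2W^{1/J}\lg^2W\le\phi\,k^{\eps/2}\lg^{O(1)}m .
\end{equation}
A run that picks a safe pair and is not disturbed outputs $x_b$.

We now fix a short list of seeds, as in Newman's theorem~\cite{New91}. Sample $Z=\lceil64k/a^2\rceil$ independent seeds. For given $x$ and $b$, Hoeffding's inequality shows that their average safe fraction falls more than $a/8$ below its expectation with probability at most $e^{-2k}$. As $k2^ke^{-2k}<1$, there is a list for which this happens for no $x$ and $b$. Let $C(x)$ be the concatenation of the $Z$ tables of $x$. Its length is $ZP\le kN\lg^{O(1)}m\le m^{r+1}$.

Suppose that at most a $k^{-\eps}$ fraction of $C(x)$ is corrupted, and run the test for $b$ with a uniformly random seed from the list. The average of $\phi$ over the tables is at most $k^{-\eps}$. By~\eqref{eq:disturbed}, the run is disturbed with probability at most $k^{-\eps/2}\lg^{O(1)}m\le a/8$. Hence it outputs $1$ with probability at least $a-a/8-a/8=3a/4$ if $x_b=1$, and at most $a/4+a/8+a/8=a/2$ if $x_b=0$.

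The decoder makes $\lceil144/a\rceil$ independent runs, and outputs $1$ if at least a $5a/8$ fraction of them do. By Chebyshev's inequality, it is correct with probability at least $2/3$. It reads $O(T/a)=O(T^2)$ symbols. This proves Theorem~\ref{thm:main}, given the two lemmas.

\paragraph{Proof of Lemma~\ref{lem:safe}.}
Let $M=\gamma N/k$. Call the input \emph{typical} if:
\begin{enumerate}
\item[(T1)] any $r-1$ sets from different families have at most $2\gamma k^2$ common elements in each class;
\item[(T2)] any $r$ sets with different indices $(\ell',i)$ have at most $t$ common elements.
\end{enumerate}
These counts are binomial, with means $(U/k^2)p^{r-1}=\gamma k^2$ and $Up^r=\gamma$. There are $m^{O(1)}$ of them, so by Chernoff bounds the input is typical with probability $1-m^{-\omega(1)}$.

Next, $|\Lambda|$ is a sum over $e\in[U]$ of a product of $r$ binomial counts. One is the number of marked variables with element $e$, which has mean $pm/k\ge k$. The others count the sets that contain $e$ in each family $\ell'\ne\ell$, and have mean $pm$. With probability $1-m^{-\omega(1)}$, all these counts are within a factor $1\pm1/(20r)$ of their means. Since $U(pm)^r/k=M$, this gives
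\begin{equation}\label{eq:size}
0.9M\le|\Lambda|\le1.1M.
\end{equation}

By the \emph{state} we mean the input, the coins of the data structure, $\ell$ and $s$. It determines the pairs, the weights, the flags, and the keys that each pair looks up. Conditioned on the state, the variables of family $\ell$ are still marked independently. If $x_b=1$, each present variable is marked with probability $1/k$, and no absent one is marked. If $x_b=0$, each absent variable is marked with probability $(p/k)/(1-p)\le2k^{-5}$, and no present one is marked.

In each of the two cases below, we define from the state a set $\Pi$ of pairs on which the test outputs $x_b$. Whenever the input is typical, it will satisfy the following for every key $y$:
\begin{enumerate}
\item[(A)] among the pairs in $\Pi$ that belong to any one variable, at most $\mu(y)/k$ look up $y$;
\item[(B)] conditioned on the state, the expected number of marked pairs in $\Pi$ that look up $y$ is at most $\mu(y)/k$.
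\end{enumerate}
Call the seed \emph{good} if the input is typical, \eqref{eq:size} holds, $H$ does not fail, and each key $y$ is looked up by at most $t\mu(y)/k$ marked pairs in $\Pi$. Given a typical input, (A), (B) and~\eqref{eq:chernoff} show that the last condition fails with probability at most $W2^{-t}$. The string $H$ is independent of the weights, so it fails with probability at most $1/W\le1/(4N)$. Hence the seed is good with probability at least $1-1/N$.

For a good seed we declare $\Pi\cap\Lambda$ safe, and for other seeds nothing is safe. Items 1--3 of the lemma then hold. It remains to define $\Pi$ and to check (A), (B) and item 4.

\medskip\noindent\textbf{(Case $x_b=1$)}
Let $\mathcal Q$ be the set of queries that have exactly one witness and that the data structure answers correctly. A query has exactly one witness with probability $Up^r(1-p^r)^{U-1}\ge\gamma(1-\gamma)$, so $\mathbb E|\mathcal Q|\ge\gamma(1-\gamma)^2N$.

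For $q\in\mathcal Q$, let $e(q)$ be its witness and $f(q)$ the class of the witness. Let $s(q)$ be the first step $j$ at which $(j,c_j(q),f(q))$ is flagged, or $T+1$ if there is no such step. Suppose that $j=s(q)\le T$, and write $c=c_j(q)$ and $f=f(q)$. We say that $q$ is \emph{crowded in family $\ell'$} if more than $d_j(c,f)/k$ of the queries counted by $d_j(c,f)$ agree with $q$ in coordinate $\ell'$. A query with $s(q)=T+1$ is not crowded in any family. Define
\[
\Pi=\{(q,e(q)): q\in\mathcal Q,\ s(q)=s,\text{ and $q$ is not crowded in family $\ell$}\}.
\]
The test outputs $1$ on these pairs, since it either reads a flag or obtains the correct answer.

Consider a key $(j,c)$ with $j<s$. At most $d_j(c)$ pairs in $\Pi$ look it up, which gives (B). Suppose that one of them belongs to a variable whose element lies in class $f$. Then $(j,c,f)$ is not flagged, because $j<s$. All the pairs of this variable in $\Pi$ that look up $(j,c)$ are counted by $d_j(c,f)<d_j(c)/k$, which gives (A).

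Now consider a key $(s,c,f)$. The pairs in $\Pi$ that look it up are counted by $d_s(c,f)$, which gives (B). Those that belong to one variable agree in coordinate $\ell$ and are not crowded in family $\ell$. There are thus at most $d_s(c,f)/k$ of them, which gives (A). No other keys are looked up.

For item 4, fix a flagged triple $(j,c,f)$. In each coordinate, at most $k$ values occur in more than a $1/k$ fraction of the queries counted by $d_j(c,f)$. So this triple accounts for at most $k^r$ queries that are crowded in all $r$ families. There are at most $TSk$ flagged triples, and hence at most $TSk^{r+1}\le TN/k^2$ such queries in total. Every other query in $\mathcal Q$ contributes a pair to $\Pi$ for at least one of the $r(T+1)$ values of $(\ell,s)$. Since $(\ell,s)$ is independent of the input and the coins,
\[
\mathbb E|\Pi\cap\Lambda|=\frac{\mathbb E|\Pi|}{k}\ge\frac{\gamma(1-\gamma)^2N-TN/k^2}{k\,r(T+1)}\ge\frac{0.9M}{r(T+1)}=1.8aM .
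\]
As $|\Pi|\le N$, the seeds that are not good contribute at most $1$ to this expectation. By~\eqref{eq:size}, the expected safe fraction is at least $(1.8aM-1)/(1.1M)\ge a$.

\medskip\noindent\textbf{(Case $x_b=0$)}
For a pair $(q,e)$ and a step $j$, let $u_j(q,e)$ be the number of queries $q'\ne q$ such that $q'_\ell=q_\ell$, $c_j(q')=c_j(q)$, and $e$ is a candidate of $q'$. Call the pair \emph{light} if $u_j(q,e)\le d_j(c_j(q))/k^3$ for all $j\in\{1,\dots,T\}$. Let $\Pi$ be the set of light pairs on which the test outputs $0$.

Let $y$ be a key $(j,c)$ or $(j,c,f)$. By lightness, at most $1+d_j(c)/k^3\le\mu(y)/k$ pairs of one variable in $\Pi$ look up $y$. This is (A). By (T1), each query has at most $2\gamma k^2$ candidates per class, and at most $2\gamma k^4$ in total. The expected number of marked pairs that look up $(j,c)$ is therefore at most $d_j(c)\cdot2\gamma k^4\cdot2k^{-5}\le d_j(c)/k$. For $(j,c,f)$, it is at most $d_j(c)\cdot2\gamma k^2\cdot2k^{-5}\le d_j(c)/k^3$. This is (B).

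For item 4, we count the marked pairs outside $\Pi$. There are three kinds.
\begin{enumerate}
\item \emph{The pair is not light.} Let the input be typical. If $q'\ne q$ and $q'_\ell=q_\ell$, then $q$ and $q'$ together name at least $r$ sets outside family $\ell$. By (T2), they share at most $t$ candidates. Hence $\sum_eu_j(q,e)\le t\,d_j(c_j(q))$, where $e$ ranges over the candidates of $q$. So each query is in at most $Ttk^3$ pairs that are not light.
\item \emph{We have $s\le T$ and the test outputs $1$.} Then $e$ lies in one of the at most $k$ classes that are flagged for $(s,c_s(q))$. For a typical input, each query is in at most $k\cdot2\gamma k^2\le k^3$ such pairs.
\item \emph{We have $s=T+1$ and the test outputs $1$.} Fix $\ell$, $q$ and $e$. The event that $(q,e)$ is a marked pair has probability $p^r/k$. It involves only variables with element $e$, and it implies that $e$ is not a witness of $q$. Conditioned on it, $q$ has another witness with probability at most $Up^r=\gamma$, and the data structure errs with probability at most $\gamma$.
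\end{enumerate}
Given a typical input, the expected number of marked pairs of the first two kinds is at most $N(Tt+1)k^3\cdot2k^{-5}=2(Tt+1)M/(\gamma k)$. The expected number of the third kind is at most $NU(p^r/k)\cdot2\gamma/(T+1)=2\gamma M/(T+1)\le aM/8$. By~\eqref{eq:size}, the expected safe fraction is at least
\[
1-\frac1N-\frac{1}{0.9}\left(\frac{2(Tt+1)}{\gamma k}+\frac a8\right)\ge1-\frac a4 .
\]
This proves the lemma. \qed

\paragraph{Proof of Lemma~\ref{lem:layout}.}
Let $R=\lceil W^{1/J}\rceil$. The \emph{level} of a key $y$ is the $j\in\{0,\dots,J\}$ with $R^j\le\mu(y)<R^{j+1}$. The table has parts $0,\dots,J$, each with $W$ buckets. The string $H$ lists independent uniform buckets $h_j(y,\rho)\in[W]$ for all $j$, all $y\in[W]$ and all $\rho\in[R^j]$. A key $y$ of level $j$ is stored only in part $j$, in each of the buckets $h_j(y,\rho)$.

To look up $y$, go through $j=J,J-1,\dots,0$. In part $j$, choose $\rho\in[R^j]$ uniformly, search the bucket $h_j(y,\rho)$, and stop if $y$ is found. The search stops exactly at the level of $y$.

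Each part stores at most $\sum_y\mu(y)\le W$ copies of keys, so a bucket receives at most one in expectation. Only keys of level at most $j$ search part $j$. For such a key, assign the mass $\mu(y)/R^j<R$ to the bucket $h_j(y,\rho)$, for each $\rho$. The expected mass of a bucket is at most $1$. By~\eqref{eq:chernoff} and a union bound, with probability at least $1-1/W$ every bucket holds at most $\lg^2W$ keys and has mass at most $R\lg^2W$. The sum in item 2 is at most the mass of the bucket that contains $z$, so item 2 follows.

Finally, we search a bucket with two reads, by hashing modulo a small prime as in~\cite{FKS84}. The differences between the keys in a bucket have at most $\lg^5W$ prime divisors in total. Hence the keys are distinct modulo some prime $\pi\le\lg^6W$. The bucket consists of one symbol that holds $\pi$, and $\lfloor\lg^6W\rfloor$ slots. Slot $y\bmod\pi$ holds $y$ and its value. The total length is $(J+1)W(\lfloor\lg^6W\rfloor+1)\le W\lg^7W$. \qed

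\section{Reductions from Set Disjointness}\label{sec:reductions}
In this section we prove Theorem~\ref{thm:consequences}. The reductions are of a standard kind (compare~\cite{GKLP17,CP10,PR14,CDLMW14}), and we include them to check the parameters.

Suppose that one of the listed problems has a data structure with $T=O(1)$ and $S\le n^{r-\delta}$ for a constant $\delta\in(0,1]$ and infinitely many $n$, where $r=2$ except in item 2. Put $\alpha=\delta/(2r)$. Let $m$ be the largest power of two with $4rm^{1+\alpha}\le n$, and let $U$ be the smallest power of two that is at least $m^\alpha$. Then $2rmU\le n$ and $n=O(m^{1+\alpha})$, so $S=O(m^{r-\delta/2})$.

We show below that $r$-Set Disjointness with these $m$ and $U$ can be solved with $O(1)$ probes and $S+O(n)\le m^{r-\delta/3}$ cells. Theorem~\ref{thm:main}, applied with the $\eps$ of Hypothesis~\ref{hyp:word}, then gives codes for infinitely many $k$ with $O(1)$ queries, symbols of $O(\lg k)$ bits and length $k^{O(1)}$. This contradicts the hypothesis. Item 2 needs no reduction, since the sets have total size at most $rmU\le n$. For the other items, note that $m^2U\ge n$ for large $n$.

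\paragraph{The Cyclic Group.}
Let $V=2Um^2$, and take
\[
A_1=\{2Ui+e: e\in X_{1,i}\},\qquad A_2=\{2Umj+U-e': e'\in X_{2,j}\}.
\]
These integers lie in $[0,V)$. Pad both sets to size $n$ with integers from $[V,2V)$. All sums are below $4V\le n^2\le|G|$, so none of them wraps around.

To answer $(i,j)$, ask for $z=2U(i+mj)+U<V$. No padding element can take part in a sum equal to $z$. Every other sum has the form $2U(i'+mj')+(U+e-e')$ with $0<U+e-e'<2U$. It equals $z$ exactly if $i'=i$, $j'=j$ and $e=e'$.

\paragraph{The XOR Group.}
We use $2\lg m+\lg U+2\le2\lg n$ coordinates, and set any others to zero. Take
\[
A_1=\{(i,0,e,00): e\in X_{1,i}\},\qquad A_2=\{(0,j,e,00): e\in X_{2,j}\}.
\]
Pad $A_1$ with elements ending in $10$, and $A_2$ with elements ending in $01$. Then $(i,j,0,00)$ is a sum exactly if $X_{1,i}$ and $X_{2,j}$ intersect.

\paragraph{Graphs and Arrays.}
Create a vertex for each set and each element. Add an edge from $X_{1,i}$ to each of its elements, and from each element of $X_{2,j}$ to $X_{2,j}$. There are at most $2mU\le n$ edges, and we pad with isolated edges. Then $X_{1,i}$ reaches $X_{2,j}$ exactly if the sets intersect. In the undirected graph, their distance is $2$ if they intersect and at least $4$ otherwise, so any stretch below $2$ decides the query.

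For range mode, concatenate $2m$ permutations of $[U]$, and pad the array at its end. The $i$'th of the first $m$ permutations ends with $X_{1,i}$, and the $j$'th of the last $m$ begins with $X_{2,j}$. The range from that suffix through that prefix consists of the two sets and some complete permutations. If the sets intersect, every mode of the range is a witness. Two further probes into a table of the $2mU$ membership bits check whether the returned element is one. This completes the proof of Theorem~\ref{thm:consequences}.

\section{Codes from Non-Adaptive Data Structures}
In this section we prove Theorem~\ref{thm:nonadaptive}. The probes of a non-adaptive data structure are fixed before we choose which message bit controls which query. It therefore suffices to make that choice pairwise independently.

Say that a problem \emph{realizes $k$ colors} on a set $\mathcal Q$ of queries if there is a random map $h:\mathcal Q\to[k]$ with two properties. Its values are uniform and pairwise independent. Moreover, for every outcome $h$ and every $x\in\bit^k$, there is an input on which each $q\in\mathcal Q$ has answer $x_{h(q)}$.

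\begin{lemma}\label{lem:colors}
Suppose that a problem realizes $k\le N$ colors on a set of $N$ queries, and has a deterministic non-adaptive data structure with $S$ cells of $w$ bits and $T$ probes. Let $g$ be an integer with $1\le g\le N/S$ and $4Tg\le k\le8Tg$. Then there is a $(T,1/(192T^2))$-LDC with a non-adaptive decoder that encodes at least $k/96$ bits into at most $2TN/g$ symbols of $w$ bits.
\end{lemma}

We first apply the lemma, and then prove it.

\paragraph{Constructing $A_1$ and $A_2$.}
Let $k\le n$ be a power of two, and let $\mathcal Q$ be the subgroup of the $N=n^2$ elements whose last bit is $0$. Let $h:\mathcal Q\to\bit^{\lg k}$ be a uniformly random affine map over $\mathbb F_2$. Its values are uniform and pairwise independent.

The kernel of the linear part of $h$ has at least $n^2/k\ge n$ elements. Let $A_2$ be a subspace of this kernel with exactly $n$ elements. For any $x$, the set $\{z\in\mathcal Q: x_{h(z)}=1\}$ is a union of at most $n$ cosets of $A_2$. Let $A_1$ contain one element of each of these cosets, and pad it to size $n$ with elements outside $\mathcal Q$. Then $z\in\mathcal Q$ lies in $A_1+A_2$ exactly if $x_{h(z)}=1$. So $3$SUM-Indexing realizes $k$ colors on $\mathcal Q$.

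\paragraph{Analysis.}
Take $g=\lfloor\min\{n^2/S,n/(8T)\}\rfloor\ge1$, and let $k$ be a power of two in $[4Tg,8Tg]$. Then $k\le n$. Since $S\ge n$, we have $g\ge n^2/(16TS)$. Lemma~\ref{lem:colors} thus encodes at least $n^2/(384S)$ bits into at most $32T^2S$ symbols, which proves Theorem~\ref{thm:nonadaptive}.

\paragraph{Proof of Lemma~\ref{lem:colors}.}
Assume that every query makes exactly $T$ probes. For each step $j$ and cell $c$, split the queries in $\mathcal Q$ whose $j$'th probe is $c$ into \emph{blocks} of size $g$, with at most one smaller block. There are at most $T(N/g+S)\le2TN/g$ blocks. The code has one position per block, and this position holds the content of the corresponding cell. Each query can be answered from the positions of its $T$ blocks.

Call a query \emph{isolated} if no other query in any of its blocks has the same color under $h$. A query fails to be isolated with probability at most $Tg/k\le1/4$. So with probability at least $1/2$, at least $N/2$ queries are isolated. Also, $\sum_b|h^{-1}(b)|^2$ has expectation at most $N+N^2/k\le2N^2/k$, so it is at most $6N^2/k$ with probability at least $2/3$. Fix an $h$ for which both events hold.

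Call a color \emph{rich} if it has at least $N/(4k)$ isolated queries. The rich colors together have at least $N/4$ isolated queries. By Cauchy--Schwarz, their number is at least $(N/4)^2/(6N^2/k)=k/96$. To encode a message, place its bits in the coordinates of $x$ that are rich colors, and set the other coordinates to $0$. Then build the data structure on an input with answers $x_{h(q)}$.

To decode the bit of a rich color, pick one of its isolated queries uniformly and answer it. These queries use pairwise disjoint sets of positions. The number of corrupted positions is at most
\[
\frac{2TN/g}{192T^2}=\frac{N}{96Tg}\le\frac{N}{12k},
\]
so at most a third of them are affected. \qed

\section{Lower Bounds in the Bit Probe Model}
In this section we prove Theorem~\ref{thm:bitprobe}. A deterministic query algorithm that makes $T$ adaptive bit probes is a decision tree with fewer than $2^T$ inner nodes. Probing the cells at all of these nodes makes it non-adaptive. We may therefore assume that the data structure is non-adaptive, with $T$ still constant.

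For item 2, we may assume $S\le n^2$, and we put $S'=\max\{S,n\}$. Theorem~\ref{thm:nonadaptive} gives a binary code with constant $Q$ and $\nu$, message length $\Omega(n^2/S')$ and length $O(S')$. Hence $S'=\Omega((n^2/S')^c)$, that is, $S'=\Omega(n^{2c/(c+1)})$. This exceeds $n$ for large $n$, so $S=S'$.

For item 1, the reductions of Section~\ref{sec:reductions} are deterministic and work with $w=1$. It thus suffices to rule out non-adaptive data structures for $r$-Set Disjointness with $T=O(1)$, $S\le m^{r-\delta}$ and universe size $\lfloor m^\alpha\rfloor$, for constants $\alpha,\delta\in(0,1]$ and all large $m$. Let
\[
g=\lfloor\min\{m^\delta,m^{\alpha/r}/(4T)\}\rfloor\qquad\text{and}\qquad k=4Tg.
\]
Since $k^r\le m^\alpha$, we may use $\mathbb Z_k^r$ as the universe. Choose independent uniform values $\pi_\ell(i)\in\mathbb Z_k$ for all $\ell$ and $i$, and let $h(q)=\pi_1(q_1)+\dots+\pi_r(q_r)$. These colors are uniform and pairwise independent. For $x\in\bit^k$, define
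\[
X_{\ell,i}=\{e\in\mathbb Z_k^r: e_\ell=\pi_\ell(i)\text{ and }x_{e_1+\dots+e_r}=1\}.
\]
The only possible witness of $q$ is $(\pi_1(q_1),\dots,\pi_r(q_r))$, and it is a witness exactly if $x_{h(q)}=1$. So the problem realizes $k$ colors on all $m^r$ queries. Lemma~\ref{lem:colors} now gives a binary code with constant $Q$ and $\nu$, message length $m^{\Omega(1)}$ and length $O(m^r)$. For large $m$, this contradicts Hypothesis~\ref{hyp:bit}. \qed

\end{document}
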